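\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\thick}{thick}

\begin{document}

\title{On the BMR Localization Theorem in Small Characteristic}
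\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The derived localization theorem of Bezrukavnikov, Mirkovi\'c and Rumynin
\cite{BMR} recovers a complex of crystalline $\D$-modules on a flag variety from
its derived global sections, provided the characteristic $p$ exceeds the Coxeter
number $h$. This paper treats all primes. We prove that derived localization
holds for Berthelot's differential operators of level $m$ on $G/B$ if and only
if $p^{m+1}\geq h$. In the same way, the $r$th Frobenius direct image of the
structure sheaf generates the derived category of every $G/P$ as soon as
$p^r\geq h$. For $G/B$ this second bound is also exact, with at most three
exceptions. Both results allow twists by line bundles, and neither places any
restriction on $p$ or on the root system.
\end{abstract}

\subjclass[2020]{Primary 14M15, 20G05; Secondary 14F08, 14F10, 14G17}

\maketitle

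\section{Introduction}

If $G$ is a complex reductive group, a $\D$-module on its flag variety is
determined by its global sections \cite{BB}. In characteristic $p>0$ this fails
for modules, but it can survive for complexes. The basic result is due to
R.~Bezrukavnikov, I.~Mirkovi\'c and D.~Rumynin \cite[Theorem 3.2]{BMR}. When $p$
is larger than the Coxeter number $h$, derived global sections give an
equivalence between the derived category of crystalline $\D$-modules with a
regular twist and that of modules over a central reduction of the enveloping
algebra. We will call this ``the localization theorem.'' It implies, for $p>h$,
that the Frobenius direct image $F_*\cO_{G/P}$ generates the derived category of
$G/P$; see \cite[Corollary 1.1]{Sa}.

For $p<h$ there are no regular integral weights. The natural remedy is to
iterate the Frobenius morphism, that is, to replace $F_*\cO$ by $F^r_*\cO$ and
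crystalline operators by Berthelot's operators of level $r-1$. One is then faced
with the problem of deciding for which $r$ generation and localization hold.
This line of work goes back to Hashimoto, Kaneda and Rumynin \cite{HKR}, who
treated projective spaces and the flag variety of $SL_3$. Explicit
decompositions have since been obtained for $Sp_4$ \cite{KY}, for quadrics
\cite{La}, \cite{Ach}, and for Grassmannians of planes \cite{RSV}. Varieties on
which some $F^r_*\cO$ is a generator are studied, under the name $F$-thick, in
\cite[\S 4]{BILMP}. For a general root system and $p<h$, the closest result we
know is Haastert's theorem \cite{Haa} that modules over the full ring of
differential operators on $G/B$ are generated by their global sections. It
concerns the limit over all levels. Here we determine the exact level.

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $G$ be a
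connected reductive group over $k$ with an irreducible root system $R$, chosen
as in Section \ref{sec:back}, and let $\B=G/B$ be its flag variety. For a power
$q$ of $p$, call a weight $\lambda$ \emph{$q$-regular} if
\[
\langle\lambda+\rho,\alpha^\vee\rangle\notin q\Z\qquad\text{for all }\alpha\in R.
\]
Such weights exist if and only if $q\geq h$, and then $0$ is one of them. Denote
by $\D^{(m)}_\lambda$ the sheaf of differential operators of level $m\geq 0$ on
the line bundle $\cL(\lambda)$, and by $D(\D^{(m)}_\lambda)$ the derived category
of quasi-coherent $\D^{(m)}_\lambda$-modules. The derived global sections
$\A^{(m)}_\lambda=\RG(\B,\D^{(m)}_\lambda)$ form a differential graded algebra.
We say that \emph{localization holds} for $\D^{(m)}_\lambda$ if
\[
\RG: D(\D^{(m)}_\lambda)\longrightarrow D(\A^{(m)}_\lambda)
\]
is an equivalence of triangulated categories. The same words are used on $G/P$.

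\begin{theorem}\label{T:loc}
Let $p$ be any prime, let $m\geq0$, and put $q=p^{m+1}$.
\begin{itemize}
\item[(a)] If $\lambda$ is $q$-regular, localization holds for
$\D^{(m)}_\lambda$ on $\B$. It also holds on $G/P$, for every parabolic subgroup
$P\supseteq B$ to which $\lambda$ extends.
\item[(b)] If $q<h$, localization fails for $\D^{(m)}_\lambda$ on $\B$ for every
weight $\lambda$.
\end{itemize}
In particular, localization holds for the untwisted sheaf $\D^{(m)}$ on $\B$ if
and only if $p^{m+1}\geq h$.
\end{theorem}

For $m=0$ and $p>h$, the algebra $\A^{(0)}_\lambda$ is the central reduction of
the enveloping algebra, and part (a) is the equivalence of \cite{BMR} for
integral weights. At higher levels a differential graded algebra cannot be
avoided. Indeed, Kashiwara and Lauritzen \cite{KL} showed that $SL_5/B$ is not
$\D$-affine, and with \cite{Haa} this forces $\D^{(m)}$ to have higher cohomology
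there for large $m$.

Our second result is the counterpart for coherent sheaves. An object of a
triangulated category is called a \emph{generator} if it lies in no proper thick
subcategory.

\begin{theorem}\label{T:gen}
Let $p$ be any prime, let $r\geq1$, and put $q=p^r$.
\begin{itemize}
\item[(a)] If $\lambda$ is $q$-regular, then $F^r_*\cL(\lambda)$ is a generator
of $D^b(\mathrm{coh}\,\B)$. The same holds on $G/P$ whenever $\lambda$ extends to
$P$. In particular, $F^r_*\cO_{G/P}$ is a generator for every $P$ if $q\geq h$.
\item[(b)] Suppose $q<h$, and that $(R,q)$ is not $(G_2,5)$, $(F_4,11)$ or
$(E_8,29)$. Then $F^r_*\cL$ is not a generator of $D^b(\mathrm{coh}\,\B)$ for any
line bundle $\cL$.
\end{itemize}
\end{theorem}

The bound is exact for many partial flag varieties as well. For example, on any
variety of partial flags in $k^n$ other than a point, $F^r_*\cO$ is a generator
if and only if $p^r\geq n$; see Corollary \ref{c:minuscule}. We do not know
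whether $F_*\cO_\B$ is a generator in the cases $(F_4,11)$ and $(E_8,29)$; see
Remarks \ref{r:final}. Theorem \ref{T:loc} has no such exceptions.

\medskip
Section \ref{sec:back} fixes notation and states the known results that we use.
The two theorems are proved together in Section \ref{sec:proof}, which ends with
a comparison of our argument and that of \cite{BMR}. There are three appendices.
Appendix A constructs a central element needed for Theorem \ref{T:loc}. Appendix
B deduces a form of that theorem over the Witt vectors, and Appendix C extends
Theorem \ref{T:gen}(a) to a class of singular weights.

\section{Background}\label{sec:back}

Our reference for representations of algebraic groups is Jantzen's book
\cite{J}. For differential operators we follow Berthelot \cite{Be1}, \cite{Be2}.

\subsection{Root datum}\label{s:root}
We take $G$ defined and split over $\mathbb{F}_p$, with split maximal torus $T$,
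character group $\X$, Weyl group $W$ and Lie algebra $\g$. The Borel subgroup
$B=TU$ corresponds to the negative roots. We assume that
\begin{equation}\label{e:standing}
\text{the derived group of $G$ is simply connected, and $\X/\Z R$ is torsion free.}
\end{equation}
This is no restriction on $\B$. If $G'$ is semisimple and simply connected, with
maximal torus $T'$ and scheme-theoretic center $Z'$, then $(G'\times T')/Z'$
satisfies \eqref{e:standing} and has the same flag variety. In type $A$ one may
take $GL_n$, and in types $G_2$, $F_4$, $E_8$ the simple group itself.

Fix $\rho\in\X$ with $\langle\rho,\alpha^\vee\rangle=1$ for all simple roots
$\alpha$. If $\theta$ is the highest short root, then
$\langle\rho,\theta^\vee\rangle=h-1$. Fix also a $W$-invariant positive definite
inner product $(\ ,\ )$ on $\X\otimes\mathbb{R}$, with norm $|\ |$. We write
$\bar\mu$ for the orthogonal projection of $\mu$ to the span of $R$. By
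\eqref{e:standing}, the image of $\X$ under this projection is the full weight
lattice of $R$.

\subsection{Homogeneous bundles and the Frobenius morphism}
A finite-dimensional $B$-module $E$ gives a $G$-equivariant vector bundle
$\cL(E)$ on $\B$, and the functor $\cL$ is exact. We write $k_\mu$ for the
$1$-dimensional module of weight $\mu$, and put $\cL(\mu)=\cL(k_\mu)$. Every line
bundle on $\B$ has this form, and $\cL(\rho)$ is ample. If $V$ is a $G$-module,
then
\begin{equation}\label{e:tensor}
\cL(V\otimes E)\cong V\otimes\cL(E).
\end{equation}
For the projection $\pi:\B\to G/P$ one has $R\pi_*\cO_\B=\cO_{G/P}$, by Kempf's
vanishing theorem.

The letter $F$ denotes the $k$-linear Frobenius endomorphism of $G$, $\B$ or
$G/P$ given by the $\mathbb{F}_p$-structure. The kernel of $F^r$ on $G$ is $G_r$.
A superscript $[r]$ indicates a Frobenius twist, and $[-r]$ undoes it.

\subsection{Affine Weyl groups and linkage}\label{s:affine}
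The group $W_q=q\Z R\rtimes W$ acts on $\X\otimes\mathbb{R}$; we use the action
with no shift by $\rho$. It is generated by the reflections in the hyperplanes
$\langle x,\alpha^\vee\rangle\in q\Z$. The stabilizer of a point is generated by
the reflections which fix that point \cite[II.6.3]{J}. If $\lambda$ is
$q$-regular, then $\lambda+\rho$ is $W_q$-conjugate to a weight $x$ in the open
fundamental alcove, and $h-1\leq\langle x,\theta^\vee\rangle<q$. Thus $q\geq h$,
as stated in the introduction.

We need the following consequence of the strong linkage principle
\cite[II.6.13]{J}.

\begin{prop}\label{p:linkage}
Let $\mu\in\X$, and choose $w\in W$ with $w(\mu+\rho)$ dominant. If the simple
module $L(\eta)$ is a composition factor of some $H^i(\B,\cL(\mu))$, then
$w(\mu+\rho)-(\eta+\rho)$ is a sum of positive roots.
\end{prop}

\subsection{The Steinberg module}
The module $\St_r=L((p^r-1)\rho)$ is simple, projective and injective over $G_r$
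\cite[II.10.2, II.11.8]{J}. For a finite-dimensional $B$-module $E$, define a
new $B$-module by
\[
\sigma_r(E)=\Hom_{G_r}\bigl(\St_r,\Ind_B^{G_rB}E\bigr)^{[-r]}.
\]
We let $\sigma_0$ be the identity functor. The next lemma is a form of the
observation underlying the proofs of Kempf's theorem by Andersen \cite{An} and
Haboush \cite{Hab2}.

\begin{lem}\label{l:sigma}
The functor $\sigma_r$ has the following properties.
\begin{itemize}
\item[(i)] It is exact.
\item[(ii)] If $\mu=(p^r-1)\rho+p^r\nu$ with $\nu\in\X$, then
$\sigma_r(k_\mu)=k_\nu$. For all other $\mu$ one has $\sigma_r(k_\mu)=0$.
\item[(iii)] The vector bundle $\cL(\sigma_r(E))$ is a direct summand of
$F^r_*\cL(E)$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) holds because $G_rB/B$ is affine and $\St_r$ is projective over $G_r$.

The restriction of $\Ind_B^{G_rB}E$ to $G_r$ is $\Ind_{B_r}^{G_r}E$. Frobenius
reciprocity therefore gives an isomorphism of $B$-modules
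$\sigma_r(E)^{[r]}\cong\Hom_{B_r}(\St_r,E)$. Since $\St_r$ is simple over $G_r$,
it is generated over $U_r$ by its highest weight vector. So its
$U_r$-coinvariants form the $B$-module $k_{(p^r-1)\rho}$. It follows that
$\sigma_r(k_\mu)^{[r]}$ is the space of $T_r$-invariants in
$k_{\mu-(p^r-1)\rho}$, which is (ii).

The morphism $F^r:\B\to\B$ is the projection $G/B\to G/G_rB$, followed by the
isomorphism $G/G_rB\cong G/B$ induced by $F^r$. The direct image of $\cL(E)$
under the projection is the bundle attached to the $G_rB$-module
$\Ind_B^{G_rB}E$; see \cite[I.5.18--19]{J}. Now $\St_r$ is alone in its block of
$G_r$, and this block is stable under conjugation by $G$. Hence the corresponding
block component $\St_r\otimes\sigma_r(E)^{[r]}$ is a $G_rB$-direct summand of
$\Ind_B^{G_rB}E$. As $\St_r$ is a $G$-module, the bundle attached to this summand
is $\St_r\otimes\cL(\sigma_r(E))$. This proves (iii).
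\end{proof}

\subsection{Differential operators}\label{s:D}
Let $\D^{(m)}$ be the sheaf of differential operators of level $m$
\cite[\S2.2]{Be1}, and put
$\D^{(m)}_\lambda=\cL(\lambda)\otimes\D^{(m)}\otimes\cL(-\lambda)$. A
$\D^{(0)}$-module is an $\cO$-module with an integrable connection. All modules
are assumed quasi-coherent. The one fact we need about higher levels is Frobenius
descent \cite[Th\'eor\`eme 2.3.6]{Be2}, which says that $F^{m*}$ is an equivalence
from $\D^{(0)}$-modules to $\D^{(m)}$-modules. Thus, on $\B$ or on $G/P$,
\begin{equation}\label{e:descent}
N\longmapsto\cL(\lambda)\otimes F^{m*}N
\end{equation}
is an equivalence from $\D^{(0)}$-modules to $\D^{(m)}_\lambda$-modules. Taking
$N=F^*\cL(\nu)$ with its canonical connection, we see that
\begin{equation}\label{e:linemodule}
\cL(\lambda+p^{m+1}\nu)\text{ is a $\D^{(m)}_\lambda$-module for every }\nu\in\X.
\end{equation}

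Differentiating the action of $G$ on $\cL(\nu)$ gives a $G$-equivariant
homomorphism $U(\g)\to\Gamma(\B,\D^{(0)}_\nu)$. If $N$ is a $\D^{(0)}$-module and
$E$ is a $B$-module, then $\g$ acts on the sheaf $N\otimes\cL(E)$ by the Leibniz
rule, naturally in $N$ and $E$. For $E=k_\nu$, this is the action that comes from
the $\D^{(0)}_\nu$-module structure of $N\otimes\cL(\nu)$.

\begin{prop}\label{p:z}
There is a central element $z\in U(\g)$ whose image in $\Gamma(\B,\D^{(0)}_\nu)$
is $1$ if $\nu\in(p-1)\rho+p\X$, and is $0$ for all other $\nu\in\X$.
\end{prop}

This is a small part of the modular Harish-Chandra isomorphism of Kac and
Weisfeiler \cite{KW}. Since we need it for all primes, a direct proof is included
in Appendix A. The next result will be used only for three particular primes.

\begin{prop}\label{p:global}
Let $G$ be simple of type $G_2$, $F_4$ or $E_8$, and let $p$ be a good prime. For
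every $\lambda\in\X$, the map $U(\g)\to\Gamma(\B,\D^{(0)}_\lambda)$ is
surjective, and $H^i(\B,\D^{(0)}_\lambda)=0$ for $i>0$.
\end{prop}

\begin{proof}
Under these hypotheses, the map $S(\g)\to H^0(T^*\B,\cO)$ is surjective and
$H^i(T^*\B,\cO)=0$ for $i>0$; see \cite{KLT} and \cite[\S\S5.2--5.3]{BK}. Both
assertions follow by induction on the order of an operator, as in
\cite[Proposition 3.4.1]{BMR}.
\end{proof}

\subsection{Generators in derived categories}\label{s:derived}
Let $Y$ be a smooth projective variety with an ample line bundle $\mathcal{A}$.
If a complex $N$ of quasi-coherent sheaves satisfies
$\RG(Y,N\otimes\mathcal{A}^j)=0$ for all $j\in\Z$, then $N$ is acyclic. A thick
subcategory of $D^b(\mathrm{coh}\,Y)$ containing all the $\mathcal{A}^j$ is the
whole category. See \cite[Example 1.10 and Theorem 2.1]{Ne}. We write $\thick(K)$
for the smallest thick subcategory containing $K$.

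Fix a finite affine open cover of $Y$, and let $\check C(N)$ be the total
\v{C}ech complex of $N$. It computes $\RG(Y,N)$, for unbounded $N$ as well. The
functor $\check C$ is exact and commutes with direct sums.

\begin{lem}\label{l:conservative}
Localization holds for $\D^{(m)}_\lambda$ if and only if every
$M\in D(\D^{(m)}_\lambda)$ with $\RG(M)=0$ is zero.
\end{lem}

\begin{proof}
The condition is clearly necessary. We have
$\RG(M)=\RHom(\D^{(m)}_\lambda,M)$, so $\D^{(m)}_\lambda$ is a compact object,
and the condition says that its right orthogonal is zero. Keller's theorem
\cite[Theorem 4.3]{Ke} states that if an algebraic triangulated category with
direct sums has a compact object $Q$ with zero right orthogonal, then
$\RHom(Q,-)$ is an equivalence onto the derived category of the differential
graded endomorphism algebra of $Q$. This gives sufficiency.
\end{proof}

\section{A Proof of the Main Theorems}\label{sec:proof}

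\subsection{Sketch of the Proof}
In Steps 1--3 we fix a $q$-regular weight $\lambda$, and put
\begin{equation}\label{e:xi}
\xi_\nu=(q-1)\rho+q\nu-\lambda\qquad(\nu\in\X).
\end{equation}
Let $V^\nu$ be the Weyl module whose highest weight is the dominant
$W$-conjugate of $\xi_\nu$. Tensoring with $V^\nu$ merely replaces
$\cL(\lambda)$ by a direct sum of copies of itself. On the other hand, the
Steinberg block sees only those composition factors $k_{\xi+\lambda}$ of
$V^\nu\otimes k_\lambda$ for which $\xi$ has the form $\xi_{\nu'}$. We proceed as
follows.

\begin{itemize}
\item[] STEP 1: Show that, among the weights of $V^\nu$ of this form, $\xi_\nu$
is strictly the longest and occurs once. Deduce an induction principle.
\item[] STEP 2: Apply the principle to $\sigma_r$, to obtain Theorem
\ref{T:gen}(a).
\item[] STEP 3: Apply it to $\sigma_m$ followed by inversion of the central
element $z$, to obtain Theorem \ref{T:loc}(a).
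\item[] STEP 4: For $q<h$, find line bundles without cohomology, and treat the
three remaining cases of Theorem \ref{T:loc}(b) by an Euler characteristic
argument.
\end{itemize}

\subsection{Step 1 of the Proof}

\begin{lem}\label{l:longest}
The weight $\xi_\nu$ has multiplicity one in $V^\nu$. If $\nu'\neq\nu$ and
$\xi_{\nu'}$ is a weight of $V^\nu$, then $|\xi_{\nu'}|<|\xi_\nu|$.
\end{lem}

\begin{proof}
The first assertion holds because $\xi_\nu$ is an extremal weight. All weights of
$V^\nu$ lie in the convex hull of $W\xi_\nu$, and those which are not in
$W\xi_\nu$ are strictly shorter than $\xi_\nu$. So suppose
$\xi_{\nu'}=w\xi_\nu$ with $w\in W$. Then
\[
q(\nu'-\nu)=w\xi_\nu-\xi_\nu\in\Z R.
\]
Since $\X/\Z R$ is torsion free, $\nu'-\nu\in\Z R$. Hence the map
$x\mapsto wx-q(\nu'-\nu)$ belongs to $W_q$, and it fixes $\xi_\nu$. However,
\[
\langle\xi_\nu,\alpha^\vee\rangle\equiv-\langle\lambda+\rho,\alpha^\vee\rangle
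\not\equiv0\pmod q\qquad\text{for all }\alpha\in R,
\]
so $\xi_\nu$ lies on no reflecting hyperplane. Its stabilizer in $W_q$ is
trivial, and $\nu'=\nu$.
\end{proof}

\begin{prop}\label{p:principle}
Let $\Phi$ be an exact functor from finite-dimensional $B$-modules to complexes
over an abelian category, and let $\cC$ be a thick subcategory of the derived
category. Assume that
\begin{itemize}
\item[(A)] $\Phi(k_\mu)=0$ unless $\mu\in(q-1)\rho+q\X$;
\item[(B)] $\Phi(V\otimes k_\lambda)\in\cC$ for every finite-dimensional
$G$-module $V$.
\end{itemize}
Then $\Phi(k_{(q-1)\rho+q\nu})\in\cC$ for every $\nu\in\X$.
\end{prop}

\begin{proof}
Put $K_\nu=\Phi(k_{(q-1)\rho+q\nu})=\Phi(k_{\xi_\nu+\lambda})$. Any ball contains
only finitely many of the weights $\xi_\nu$, so we may argue by induction on
$|\xi_\nu|$.

The $B$-module $V^\nu\otimes k_\lambda$ has a composition series with factors
$k_{\xi+\lambda}$, where $\xi$ runs over the weights of $V^\nu$, counted with
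multiplicity. Applying $\Phi$ gives a finite filtration of the complex
$\Phi(V^\nu\otimes k_\lambda)$. By (A), its sections are zero except for the
$K_{\nu'}$ with $\xi_{\nu'}$ a weight of $V^\nu$. By Lemma \ref{l:longest},
exactly one of these has $\nu'=\nu$, and all the others have
$|\xi_{\nu'}|<|\xi_\nu|$. The latter lie in $\cC$ by induction. So $K_\nu$ is
isomorphic to $\Phi(V^\nu\otimes k_\lambda)$ in the Verdier quotient by $\cC$.
By (B) it is zero there, and hence $K_\nu\in\cC$.
\end{proof}

\subsection{Step 2 of the Proof}
Let $q=p^r$. Take $\cC=\thick(F^r_*\cL(\lambda))$ and
$\Phi(E)=\cL(\sigma_r(E))$. By parts (i) and (ii) of Lemma \ref{l:sigma}, the
functor $\Phi$ is exact and satisfies (A). By part (iii) and \eqref{e:tensor},
the bundle $\Phi(V\otimes k_\lambda)$ is a direct summand of
\[
F^r_*\cL(V\otimes k_\lambda)\cong\bigl(F^r_*\cL(\lambda)\bigr)^{\oplus\dim V}.
\]
So (B) holds too. Proposition \ref{p:principle} now shows that $\cC$ contains
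$\Phi(k_{(q-1)\rho+q\nu})=\cL(\nu)$ for every $\nu$. By \S\ref{s:derived},
$\cC=D^b(\mathrm{coh}\,\B)$.

Suppose $\lambda$ extends to $P$, with associated line bundle $\cL_P(\lambda)$ on
$G/P$. Then $R\pi_*F^r_*\cL(\lambda)=F^r_*\cL_P(\lambda)$. So $R\pi_*$ carries
all of $D^b(\mathrm{coh}\,\B)$ into $\thick(F^r_*\cL_P(\lambda))$. Every object
$K$ of $D^b(\mathrm{coh}\,G/P)$ is isomorphic to $R\pi_*\pi^*K$, and Theorem
\ref{T:gen}(a) follows.

\subsection{Step 3 of the Proof}
Let $q=p^{m+1}$, and let $M$ be a complex of $\D^{(m)}_\lambda$-modules on $\B$
with $\RG(M)=0$. By Lemma \ref{l:conservative}, we must show that $M$ is acyclic.
Using \eqref{e:descent}, write $M=\cL(\lambda)\otimes F^{m*}N$ for a complex $N$
of $\D^{(0)}$-modules. The projection formula gives
\begin{equation}\label{e:hyp}
\RG\bigl(\B,N\otimes F^m_*\cL(\lambda)\bigr)=0.
\end{equation}

The $p$-curvature of $N$ need not vanish, so we cannot descend along $F$ once
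more. Instead we use the element $z$ of Proposition \ref{p:z}. By \S\ref{s:D},
$\check C(N\otimes\cL(E'))$ is a complex of $U(\g)$-modules, naturally in the
$B$-module $E'$. Define a functor from $B$-modules to complexes of vector spaces
by
\[
\Phi(E)=k[z,z^{-1}]\otimes_{k[z]}\check C\bigl(N\otimes\cL(\sigma_m(E))\bigr),
\]
where $k[z]$ denotes a polynomial ring whose variable acts as $z$. This is a
composite of exact functors. Let $\cC$ consist of the acyclic complexes.

We compute $\Phi(k_\mu)$. By Lemma \ref{l:sigma}(ii), it vanishes unless
$\mu=(p^m-1)\rho+p^m\mu'$ for some $\mu'\in\X$, and then
$\sigma_m(k_\mu)=k_{\mu'}$. By Proposition \ref{p:z}, the element $z$ acts on
$N\otimes\cL(\mu')$ as the identity if $\mu'=(p-1)\rho+p\nu$ for some $\nu\in\X$,
and as zero otherwise. Since
\[
(p^m-1)\rho+p^m\bigl((p-1)\rho+p\nu\bigr)=(q-1)\rho+q\nu,
\]
condition (A) holds, and
\[
\Phi(k_{(q-1)\rho+q\nu})=\check C\bigl(N\otimes\cL((p-1)\rho+p\nu)\bigr).
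\]

Next, let $V$ be a finite-dimensional $G$-module. As in Step 2, the bundle
$\cL(\sigma_m(V\otimes k_\lambda))$ is a direct summand of a sum of copies of
$F^m_*\cL(\lambda)$. By \eqref{e:hyp}, the complex
$\check C(N\otimes\cL(\sigma_m(V\otimes k_\lambda)))$ is acyclic. (The splitting
need not respect the action of $\g$, as acyclicity concerns only the underlying
vector spaces.) It remains acyclic after $z$ is inverted, so (B) holds.

Proposition \ref{p:principle} now gives
\[
\RG\bigl(\B,N\otimes\cL((p-1)\rho)\otimes\cL(p\nu)\bigr)=0
\qquad\text{for all }\nu\in\X.
\]
The bundles $\cL(p\nu)$ include all powers of the ample bundle $\cL(p\rho)$. By
\S\ref{s:derived}, $N$ is acyclic, and therefore so is $M$.

Finally, let $M=\cL_P(\lambda)\otimes F^{m*}N$ be a complex on $G/P$ with
$\RG(M)=0$. Then $\pi^*M=\cL(\lambda)\otimes F^{m*}\pi^*N$ is a complex of
$\D^{(m)}_\lambda$-modules on $\B$ with the same derived global sections. It is
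acyclic by what we have just proved. Since $\pi$ is faithfully flat, $M$ is
acyclic. This proves Theorem \ref{T:loc}(a).

\subsection{Step 4 of the Proof}
We now drop the regularity assumption on $\lambda$. Recall that $R$ has a nonzero
minuscule dominant weight $\varpi$ unless it is of type $G_2$, $F_4$ or $E_8$.
Such a weight satisfies
\begin{equation}\label{e:minuscule}
2(\bar\rho,\varpi)=h\,|\varpi|^2.
\end{equation}
Indeed, the operator $x\mapsto\sum_{\alpha>0}\langle x,\alpha^\vee\rangle\alpha$
on the span of $R$ commutes with $W$, so it is a scalar. Its trace is $|R|$, so
the scalar is $h$. As $\langle\varpi,\alpha^\vee\rangle\in\{0,1\}$ for
$\alpha>0$, we get
$h|\varpi|^2=\sum_{\alpha>0}\langle\varpi,\alpha^\vee\rangle(\alpha,\varpi)
=\sum_{\alpha>0}(\alpha,\varpi)=2(\bar\rho,\varpi)$.

\begin{lem}\label{l:acyclic}
Suppose $q<h$, and that $(R,q)$ is not $(G_2,5)$, $(F_4,11)$ or $(E_8,29)$. Then
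each coset $\lambda+q\X$ contains a weight $\mu$ with $\RG(\B,\cL(\mu))=0$.
\end{lem}

\begin{proof}
Choose $\mu\in\lambda+q\X$ with $|\bar\mu+\bar\rho|$ minimal, and let $x$ be the
dominant $W$-conjugate of $\bar\mu+\bar\rho$. The weight lattice of $R$ is
$W$-stable, so minimality gives $|x-q\omega|\geq|x|$ for every $\omega$ in that
lattice. Equivalently, $2(x,\omega)\leq q|\omega|^2$.

Suppose some $H^i(\B,\cL(\mu))$ has a composition factor $L(\eta)$. For dominant
$\omega$, Proposition \ref{p:linkage} gives
\[
2(\bar\rho,\omega)\leq2(\bar\eta+\bar\rho,\omega)\leq2(x,\omega)\leq q|\omega|^2.
\]
If $R$ has a minuscule weight $\varpi$, take $\omega=\varpi$. Then
\eqref{e:minuscule} yields $h\leq q$, a contradiction. Otherwise take
$\omega=\theta$. This yields $h-1\leq q$, so $q=h-1$. The Coxeter numbers of
$G_2$, $F_4$, $E_8$ are $6$, $12$, $30$, so we are in one of the excluded cases.
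\end{proof}

Let $\mu=\lambda+q\nu$ be as in the lemma, with $q=p^r$. Then
\[
\RG\bigl(\B,\cL(\nu)\otimes F^r_*\cL(\lambda)\bigr)=\RG(\B,\cL(\mu))=0.
\]
The objects $K$ with $\RG(\B,\cL(\nu)\otimes K)=0$ form a thick subcategory. It
contains $F^r_*\cL(\lambda)$, but not $\cL(-\nu)$. This proves Theorem
\ref{T:gen}(b). With $r=m+1$, the bundle $\cL(\mu)$ is, by \eqref{e:linemodule},
a nonzero $\D^{(m)}_\lambda$-module killed by $\RG$. This proves Theorem
\ref{T:loc}(b) outside the three excluded cases.

In those cases $q=h-1$ is itself a prime, so $m=0$ and $p=q$. This prime is good,
and we may take $G$ simple. Fix $\lambda$, and suppose that localization holds
for $\D=\D^{(0)}_\lambda$. By Proposition \ref{p:global}, the algebra
$\A^{(0)}_\lambda$ may be replaced by the ring $A=\Gamma(\B,\D)$, which is a
quotient of $U(\g)$.

Since $p<h$, there is a root $\alpha$ with
$\langle\lambda+\rho,\alpha^\vee\rangle\in p\Z$. As
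$\langle\X,\alpha^\vee\rangle=\Z$, we can choose $\mu\in\lambda+p\X$ with
$\langle\mu+\rho,\alpha^\vee\rangle=0$. By Weyl's formula for the Euler
characteristic \cite[II.5.10]{J}, the alternating sum
$\sum_i(-1)^i[H^i(\B,\cL(\mu))]$ vanishes in the Grothendieck group of
finite-dimensional $G$-modules, and hence in that of $U(\g)$-modules. The action
of $\g$ here is the one coming from the $\D$-module structure
\eqref{e:linemodule}. Because $A$ is a quotient of $U(\g)$, the sum also vanishes
in the Grothendieck group of finite-dimensional $A$-modules. Consequently
\begin{equation}\label{e:euler}
\chi\bigl(\RHom_A(Q,\RG(\cL(\mu)))\bigr)=0
\quad\text{for every perfect complex $Q$ of $A$-modules.}
\end{equation}
The $\D$-module $\D\otimes_{\cO}\cL(\mu)$ is a compact object of $D(\D)$. Under
the assumed equivalence it goes to a perfect complex $Q$, and
\[
\RHom_A(Q,\RG(\cL(\mu)))\cong\RHom_\D(\D\otimes_\cO\cL(\mu),\cL(\mu))
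\cong\RG(\B,\cO)=k.
\]
This contradicts \eqref{e:euler}. The proofs of Theorems \ref{T:loc} and
\ref{T:gen} are now complete. \qed

\begin{cor}\label{c:minuscule}
Suppose $P$ has a character $\omega$ such that $\bar\omega$ is a nonzero
minuscule dominant weight. (In type $A$ this is true of every $P\neq G$.) Then,
for $r\geq1$, the following are equivalent: $F^r_*\cO_{G/P}$ is a generator;
localization holds for $\D^{(r-1)}$ on $G/P$; $p^r\geq h$.
\end{cor}

\begin{proof}
By parts (a) of the theorems, it remains to consider $q=p^r<h$. By
\eqref{e:minuscule},
\[
|\bar\rho-q\bar\omega|^2=|\bar\rho|^2-q(h-q)|\bar\omega|^2<|\bar\rho|^2.
\]
If $L(\eta)$ were a composition factor of some $H^i(\B,\cL(-q\omega))$, then
Proposition \ref{p:linkage} would give
$|\bar\rho|\leq|\bar\eta+\bar\rho|\leq|\bar\rho-q\bar\omega|$. So
$\cL_P(-q\omega)=F^{r*}\cL_P(-\omega)$ has no cohomology. The argument following
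Lemma \ref{l:acyclic} now applies on $G/P$.
\end{proof}

\subsection{Summary, and comparison with the approach in \cite{BMR}}
The proof in \cite{BMR} first computes $\RG(\D^{(0)}_\lambda)$, and then uses a
Calabi--Yau property of the cotangent bundle to exclude a nontrivial
semiorthogonal decomposition. At higher levels $\A^{(m)}_\lambda$ is not known in
general. Moreover, for $p<h$, central characters do not separate the weights of a
$q$-alcove, so the translation principle is not available. Our argument needs to
separate only the Steinberg block, and this can be done for every prime. The
regularity of $\lambda$ enters only through Lemma \ref{l:longest}.

Several ingredients have earlier appearances. The functor $\sigma_r$ is a relative
of the Frobenius contraction of Gros and Kaneda \cite{GK}. Translation from the
weight $-\rho$ is used in \cite{BMR} to split an Azumaya algebra. Triangularity
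arguments with extremal weights go back to Hulsurkar \cite{Hu} and Steinberg
\cite{St}, and have been applied to derived categories of flag varieties by
Samokhin and van der Kallen \cite{SvdK}. The point here is that these ideas,
combined, require regularity only modulo $q$.

\begin{rems}\label{r:final}
(a) In the case $(G_2,5)$, the flag variety maps onto a five-dimensional quadric.
There $F_*\cO$ is a sum of copies of $\cO,\cO(-1),\dots,\cO(-4)$, by the
decompositions in \cite{La} and \cite{Ach}, so $F_*\cO_\B$ is not a generator. We
have not decided whether $F_*\cO_\B$ is a generator for $(F_4,11)$ or $(E_8,29)$.
Nor do we claim that the bound $p^r\geq h$ is exact on every $G/P$.

(b) For $r\geq2$, regularity is not a necessary condition on an individual
weight. Take type $A_2$ and $p\geq3$. In terms of fundamental weights, let
$\lambda_0=(0,p-2)$, $\nu=(1,p-2)$ and $\lambda=\lambda_0+p\nu$. Then
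$\langle\lambda+\rho,\theta^\vee\rangle=p^2$, while $\nu$ is $p$-regular. Nonzero
sections give maps $\cO\to F_*\cL(\lambda_0)\to F_*\cL((p-1)\rho)=\St_1\otimes\cO$
whose composite is nonzero, and hence split. So $F_*\cL(\nu)$ is a direct summand
of $F^2_*\cL(\lambda)$, and the latter is a generator.
\end{rems}

\section{Appendix A}

Here we prove Proposition \ref{p:z}. The algebra $U(\g)$ is a finite module over
its $p$-center $Z_p$, a polynomial ring. Let $\mathfrak m\subset Z_p$ be the
maximal ideal for which $u=U(\g)/\mathfrak mU(\g)$ is the restricted enveloping
algebra. Let $e\in u$ be the block idempotent of $\St_1$. It acts as $1$ on
$\St_1$ and as $0$ on every other simple $u$-module.

We first show that $e$ lifts to the center $Z$ of $U(\g)$. Lift $e$ to an
idempotent $\hat e$ of the $\mathfrak m$-adic completion $\widehat U$ of $U(\g)$.
The finite $\widehat Z_p$-modules $\hat e\widehat U(1-\hat e)$ and
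$(1-\hat e)\widehat U\hat e$ are direct summands of $\widehat U$ which vanish
modulo $\mathfrak m$. By Nakayama's lemma they are zero, so $\hat e$ is central.
Formation of the center commutes with the flat base change
$Z_p\to\widehat Z_p$. Hence $\hat e\in Z\otimes_{Z_p}\widehat Z_p$, and $e$ is the
image of an element of $Z$.

Each simple $u$-module defines a closed point of $\operatorname{Spec}Z$. The
point is fixed by $G$, because the module extends to $G$. By the previous
paragraph, the point defined by $\St_1$ differs from the finitely many points
defined by the other simple $u$-modules. Now $Z$ is a finitely generated algebra
with a rational action of $G$. By geometric reductivity \cite{Hab1}, invariants
separate disjoint closed $G$-stable subsets of $\operatorname{Spec}Z$. So there
is an element $z\in Z^G$ which acts as $1$ on $\St_1$ and as $0$ on all other
simple $u$-modules.

The image of $z$ in $\Gamma(\B,\D^{(0)}_\nu)$ is $G$-invariant. If it had order
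$j>0$, its symbol would be a nonzero element of $S^j(\g/\mathfrak b)^B$, where
$\mathfrak b$ is the Lie algebra of $B$. This is impossible, since the weights of
$\g/\mathfrak b$ are the positive roots. So the image is a scalar $c_\nu$, and
$z$ acts on the sheaf $\cL(\nu)$ by this scalar. For $\eta\in\X$, the bundle
$\cL(p\eta)=F^*\cL(\eta)$ has local generators which are killed by $\g$.
Therefore $c_{\nu+p\eta}=c_\nu$, and we may assume that $\nu$ is dominant and
$p$-restricted. Then $c_\nu$ is the scalar by which $z$ acts on
$L(\nu)\subseteq H^0(\B,\cL(\nu))$. This module is simple over $u$, and it is
isomorphic to $\St_1$ over $u$ exactly when $\nu\in(p-1)\rho+p\X$
\cite[II.3.10, II.3.15]{J}. The proposition follows. \qed

\section{Appendix B}

Let $\mathbb W$ be the ring of Witt vectors of $k$, and let $\B_{\mathbb W}$ be
the flag scheme over $\mathbb W$. Its sheaf $\D^{(m)}_{\mathbb W}$ of operators
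of level $m$ is flat over $\mathbb W$. It reduces modulo $p$ to $\D^{(m)}$, and on
the generic fiber it is the usual sheaf of differential operators. Noot-Huyghe
\cite{NH} proved an arithmetic form of the Beilinson--Bernstein theorem, in which
one completes and then inverts $p$. At the derived level we can say exactly when
there is no need to invert $p$.

\begin{thm}
The functor
$\RG:D(\D^{(m)}_{\mathbb W})\to
D\bigl(\RG(\B_{\mathbb W},\D^{(m)}_{\mathbb W})\bigr)$
is an equivalence if and only if $p^{m+1}\geq h$.
\end{thm}

\begin{proof}
Lemma \ref{l:conservative} holds over $\mathbb W$, with the same proof. If
$p^{m+1}<h$, Theorem \ref{T:loc}(b) provides a nonzero object on the special
fiber which is killed by $\RG$.

Suppose $p^{m+1}\geq h$ and $\RG(M)=0$. Every module is a quotient of a direct
sum of modules $\D^{(m)}_{\mathbb W}\otimes\cL$, with $\cL$ a line bundle, and
submodules of such sums are flat over $\mathbb W$. So we may assume that the
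terms of $M$ are flat over $\mathbb W$. Then $M/pM$ is a complex of
$\D^{(m)}$-modules killed by $\RG$, and it is acyclic by Theorem \ref{T:loc}(a).
Thus $p$ acts invertibly on the cohomology sheaves of $M$, and $M\cong M[1/p]$ is
a complex of $\D$-modules on the generic fiber. There the global sections functor
is exact and faithful \cite{BB}. Hence $M=0$.
\end{proof}

\section{Appendix C}

The method of Step 2 also identifies $\thick(F^r_*\cL(\lambda))$ when the
singular roots of $\lambda$ form a standard Levi subsystem. Let $I$ be a set of
simple roots, with root subsystem $R_I$, Weyl group $W_I$ and parabolic subgroup
$P\supseteq B$. For an $I$-dominant weight $\nu$, let $L_I(\nu)$ be the simple
$P$-module of highest weight $\nu$.

\begin{thm}
Let $q=p^r$. Suppose $\langle\lambda,\alpha^\vee\rangle=q-1$ for $\alpha\in I$,
and $\langle\lambda+\rho,\alpha^\vee\rangle\notin q\Z$ for
$\alpha\in R\setminus R_I$. Then
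$\thick(F^r_*\cL(\lambda))=\pi^*D^b(\mathrm{coh}\,G/P)$.
\end{thm}

\begin{proof}
The module $L_I(\lambda)$ is a Steinberg module for the Levi factor of $P$, so
its restriction to $P_rB$ is $\Ind_B^{P_rB}k_\lambda$. Since
$G_rB/P_rB\cong G_rP/P$, the module $\Ind_B^{G_rB}k_\lambda$ is the restriction of
the $G_rP$-module $\Ind_P^{G_rP}L_I(\lambda)$. Consequently $F^r_*\cL(\lambda)$
lies in the thick subcategory $\pi^*D^b(\mathrm{coh}\,G/P)$. By the tensor
identity, $\sigma_r(V\otimes k_\lambda)$ is moreover the restriction of a
$P$-module, for each $G$-module $V$.

Keep the notation $\xi_\nu$ and $V^\nu$ of \eqref{e:xi}. The weight
$(q-1)\rho-\lambda$ is fixed by $W_I$, so $\xi_{w\nu}=w\xi_\nu$ for $w\in W_I$.
The weights of $Y=\sigma_r(V^\nu\otimes k_\lambda)$ are the $\nu'$ for which
$\xi_{\nu'}$ is a weight of $V^\nu$, with the same multiplicities. The stabilizer
of $\xi_\nu$ in $W_q$ is generated by reflections for roots in $R_I$. So the
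proof of Lemma \ref{l:longest} shows that each such $\nu'$ satisfies either
$|\xi_{\nu'}|<|\xi_\nu|$ or $\nu'\in W_I\nu$.

Let $\nu$ be $I$-dominant. It occurs once as a weight of $Y$, say in the
$P$-composition factor $L_I(\nu')$. Then $\xi_\nu$ lies in the convex hull of
$W_I\xi_{\nu'}$, so $|\xi_{\nu'}|\geq|\xi_\nu|$, and therefore $\nu'=\nu$. Thus
$L_I(\nu)$ occurs once in $Y$, and every other composition factor $L_I(\nu'')$
has $|\xi_{\nu''}|<|\xi_\nu|$. As in Step 2, $\cL(Y)$ lies in
$\thick(F^r_*\cL(\lambda))$. By induction on $|\xi_\nu|$, so does every
$\cL(L_I(\nu))$. These bundles include the pullbacks of all powers of an ample
line bundle on $G/P$, and the theorem follows from \S\ref{s:derived}.
\end{proof}

\end{document}
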